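\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\vr}{\varrho}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\sW}{\mathsf W}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[A continuation criterion for free boundary MHD]{A Priori Estimates and a Lipschitz Continuation Criterion for the Free Boundary Problem of Incompressible Ideal Magnetohydrodynamics}
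\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the free boundary problem of incompressible ideal MHD without surface tension, in bounded domains of any topology and any dimension $n\ge2$. We prove a priori estimates in $H^s$ for every real $s>n/2+1$, with no extra regularity along the magnetic field. Our main result is that a smooth solution stays smooth as long as the Taylor sign condition holds uniformly, the fluid does not touch itself, and $\int(\norm{\nb v}_{L^\infty}+\norm{\nb B}_{L^\infty})\,dt$ is finite. No bound on the regularity of the free surface is assumed. The criterion is also new for the free boundary Euler equations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the incompressible ideal magnetohydrodynamics (MHD) system
\begin{subequations}\label{mhd}
\begin{align}
&\D_tv+v\cdot\nb v+\nb P=B\cdot\nb B&&\text{in }\Om_t,\\
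&\D_tB+v\cdot\nb B=B\cdot\nb v&&\text{in }\Om_t,\label{induction}\\
&\dv v=\dv B=0&&\text{in }\Om_t,
\end{align}
\end{subequations}
for the velocity $v$, the magnetic field $B$ and the total pressure $P$. The fluid fills an unknown bounded connected domain $\Om_t\subset\R^n$, $n\ge2$, with boundary $\Ga_t$ and outer unit normal $N$. The boundary conditions are
\begin{equation}\label{bc}
\Ga_t\text{ moves with normal velocity }v\cdot N,\qquad P=0\text{ and }B\cdot N=0\text{ on }\Ga_t,
\end{equation}
and the relevant stability condition is the Taylor sign condition
\begin{equation}\label{taylor}
a:=-N\cdot\nb P\ge c_0>0\quad\text{on }\Ga_t.
\end{equation}
We write $D_t=\D_t+v\cdot\nb$, and $X(t,\cdot):\overline\Om_0\to\overline\Om_t$ for the flow of $v$. A solution is \emph{smooth} if $X$ is a smooth family of diffeomorphisms and $v,B,P$ are smooth up to the boundary.

Hao and Luo \cite{HL14} proved a priori estimates in $H^{n+1}$ under \eqref{taylor} for $n=2,3$, by the geometric method of Christodoulou and Lindblad \cite{CL}. They require the fluid pressure and $|B|$ to be separately constant on $\Ga_t$, which after normalization is a special case of \eqref{bc}. They later showed that the problem can be ill-posed without \eqref{taylor} \cite{HL20}. Gu and Wang \cite{GW} constructed $H^4$ solutions in a slab, and Luo and Zhang \cite{LZ} obtained low regularity estimates in small domains. The two strongest local results are the following. Ifrim, Pineau, Tataru and Taylor \cite{IPTT2} proved well-posedness for all $n$ and all $s>n/2+1$ in the class $\mathbf H^s$ of states with $v,B,\Ga\in H^s$ and, in addition, $B\cdot\nb v,\,B\cdot\nb B\in H^{s-1/2}$. Hao and Yang \cite{HY} removed the additional condition when $n=3$, $5/2<s<4$ and the domain is diffeomorphic to a ball.

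Less is known about what must happen when these estimates break down. In the absence of a boundary, a solution persists while the gradients, or just the curls, of $v$ and $B$ belong to $L^1_tL^\infty_x$ \cite{BKM,CKS}. The known criteria with a free boundary also assume bounds on the surface. Those in \cite{WZZZ,Gi} for the Euler equations ($B=0$) and in \cite{FHYZ} for MHD involve its curvature. For the problem with surface tension see \cite{LY}. The best criterion for the Euler equations \cite[Theorem 1.7]{IPTT1} requires \eqref{taylor}, uniform thickness, and
\begin{equation}\label{old}
\sup_{t<T}\big(\norm v_{C^{1/2+\eps}}+\norm{\Ga_t}_{C^{1,\eps}}\big)+\int_0^T\big(\norm v_{W^{1,\infty}}+\norm{\Ga_t}_{C^{1,1/2}}\big)\,dt<\infty .
\end{equation}
An analogue for MHD is conjectured in \cite[Conjecture 1.12]{IPTT2}. We prove a criterion for smooth solutions of MHD in which, of the four norms in \eqref{old}, only the Lipschitz norm remains.

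We first fix the norms. Let $s>n/2+1$, and let $\eps_0=\eps_0(n,s)>0$ be small. An \emph{atlas} is a finite family of Cartesian coordinate systems $x=(x',x_n)$, called charts, together with a radius $R\le1/10$. In each chart put $Q(r)=\{|x'|<r,\ |x_n|<r\}$. A domain $\Om$ is \emph{adapted} to the atlas if the cylinders $Q(R/2)$ cover $\Ga$ and, in each chart,
\[
\Om\cap Q(8R)=\{x_n<\eta(x')\}\cap Q(8R),\qquad R^{-1}|\eta|+|\nb\eta|\le\eps_0 .
\]
It is \emph{strictly adapted} if this holds with $R/4$, $9R$, $\eps_0/2$ in place of $R/2$, $8R$, $\eps_0$. Every bounded $C^1$ domain is strictly adapted to some atlas, and its images under maps that are $C^1$ close to the identity are then adapted. We multiply $\eta$ by a fixed cutoff that equals $1$ for $|x'|\le5R$ and is supported in $|x'|<6R$, and we keep the name $\eta$. With $\omega_f$ the modulus of continuity of $f$, set
\begin{align*}
Y&=1+\norm v_{H^s(\Om)}+\norm B_{H^s(\Om)}+\sum_{\rm charts}\norm\eta_{H^s},\qquad M=1+\norm{\nb v}_{L^\infty}+\norm{\nb B}_{L^\infty},\\
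\K&=1+\sum_\pm\norm{v\pm B}_{C^{1/2}(\Om)}+\norm{\nb P}_{L^\infty(\Om)}+\norm{1/a}_{L^\infty(\Ga)},\\
\M&=M+\norm{\nb D_tP}_{L^\infty(\Om)}+\sum_{\rm charts}\norm\eta_{B^{3/2}_{\infty,1}}+\int_0^1\omega_{\nb P}(r)\frac{dr}{r^{3/2}} .
\end{align*}
The energy $E_s$ is defined in \eqref{energy}. As in \cite{CL,HL14}, it has a tangential part, a boundary part and a curl part. Our results are the following.

\begin{theorem}\label{thm.energy}
Let $n\ge2$ and $s>n/2+1$. For any smooth solution of \eqref{mhd}--\eqref{bc} with $a>0$ whose domains are adapted to a fixed atlas,
\begin{equation}\label{tame}
C^{-1}Y^2\le E_s\le CY^2,\qquad \Big|\frac{d}{dt}E_s\Big|\le C\M E_s,
\end{equation}
where $C$ depends only on $n$, $s$, the atlas and an upper bound for $\K$.
\end{theorem}

\begin{theorem}\label{thm.apriori}
Let $n\ge2$ and $s>n/2+1$. Given an atlas and $Y_0,c_0>0$, there are $\mathcal T,C>0$ with the following property. Consider a smooth solution on $[0,T]$, $T\le\mathcal T$, such that $\Om_0$ is strictly adapted, $Y(0)\le Y_0$ and $a\ge c_0$ on $\Ga_0$. Then $\Om_t$ is adapted and
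\[
E_s(t)\le2E_s(0),\qquad Y(t)\le C,\qquad a\ge c_0/2\qquad\text{for }0\le t\le T.
\]
\end{theorem}

\begin{theorem}[Main theorem]\label{thm.main}
Let $n\ge2$ and $T<\infty$. Suppose that a smooth solution of \eqref{mhd}--\eqref{bc} on $[0,T)$ satisfies
\begin{enumerate}
\item[(i)] $a\ge c_0>0$ on $\Ga_t$ for $0\le t<T$;
\item[(ii)] $\liminf_{t\to T}|X(t,y)-X(t,y')|>0$ for any two distinct points $y,y'\in\overline\Om_0$;
\item[(iii)] $\displaystyle\int_0^T\big(\norm{\nb v}_{L^\infty(\Om_t)}+\norm{\nb B}_{L^\infty(\Om_t)}\big)\,dt<\infty$.
\end{enumerate}
Then $X$, $v\circ X$, $B\circ X$ and $P\circ X$ converge in $C^\infty(\overline\Om_0)$ as $t\to T$. The limit is a smooth state on a smooth domain and satisfies \eqref{taylor}. In particular, the solution can be continued beyond $T$.
\end{theorem}

The last sentence uses \cite[Theorem 1.9]{IPTT2}: a state in $\mathbf H^s$, $s>n/2+1$, that satisfies the constraints and \eqref{taylor} generates a local solution in that class.

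Conditions (i)--(iii) are clearly necessary for the conclusion when $a>0$ on $[0,T)$. Condition (ii) only excludes self-contact, which does occur \cite{CS}. The integral in (iii) is invariant under independent dilations of space and time. We work with smooth solutions throughout, as in \cite{HL14}. The conjecture in \cite{IPTT2} is formulated for solutions of finite regularity, and we do not treat that class.

The main point is to recover the regularity of $\Ga_t$ from (iii). Along the flow of $v-B$ on the boundary, the field $v+B$ has derivative $aN$. By \eqref{taylor}, the normal can therefore be read off from an increment of $v+B$ in time. This bounds the oscillation of $N$ at scale $r$ by the integral of $M$ over a time interval of length $\sqrt r$. The intervals $[t-\sqrt r,t]$ are nested, so these bounds cannot be summed over dyadic $r$. We use instead intervals that end shortly before $t$, and carry the flatness forward to time $t$. If $\lambda$ bounds $\nb P$, the new intervals overlap $O(\log\lambda)$ times. The elliptic estimate for $\nb P$ then loses a factor $\lambda^{C\int M}$, which is harmless near $T$. A second difficulty is that the equation for $D_tP$ contains magnetic terms of apparent size $M^2$. We handle them with a transport estimate for $B\cdot\nb v$ and $B\cdot\nb B$ in a weak norm.

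Several tools come from earlier work. The splitting of the control into two parameters $\K$ and $\M$, and the idea of bounding $\nb D_tP$ up to a logarithm of the energy, are taken from \cite{IPTT1}. The smoothing change of variables is of the kind used in \cite{ABZ}, and the modified pressure is a variant of Alinhac's good unknown \cite{Al}. We measure flatness by Jones's numbers \cite{Jo} and iterate affine approximations in the manner of \cite{Ca}. The weak transport estimate is in the spirit of \cite{Vi}.

Section \ref{sec.ref} rewrites the equations and defines the energy, and Section \ref{sec.en} proves Theorem \ref{thm.energy}. Section \ref{sec.ell} contains pointwise elliptic estimates. In Section \ref{sec.surf} we bound $\K$ and the flatness of the surface under (i)--(iii). In Section \ref{sec.just} we estimate $\M$ and prove Theorems \ref{thm.apriori} and \ref{thm.main}. Facts about function spaces are collected in the appendix.

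\section{Reformulation in Els\"asser Variables and Local Coordinates}\label{sec.ref}

Put $W^\pm=v\pm B$, $W=(W^+,W^-)$, $\nb_B=B\cdot\nb$ and $D^\pm=D_t\pm\nb_B$. With summation over repeated indices, \eqref{mhd} gives
\begin{equation}\label{els}
D^\mp W^\pm=-\nb P,\qquad\dv W^\pm=0,\qquad\Delta P=-\D_iW^+_j\D_jW^-_i=-\D_i\D_j(W_i^+W_j^-).
\end{equation}
The operators $D_t$, $\nb_B$, $D^\pm$ are tangent to the moving boundary, and they commute by \eqref{induction}. The flows of $v$ and $W^\pm$ carry the fluid domains onto one another and preserve volume. The norm $\norm W_{L^2}$ is conserved. Two points $x,y$ of an adapted domain can be joined in it by a path of length at most $C|x-y|$. Hence, along each of these flows,
\begin{equation}\label{flow}
\Big|\frac d{dt}\big(x(t)-y(t)\big)\Big|\le CM|x(t)-y(t)|,\qquad\Big|\frac d{dt}N(t,x(t))\Big|\le CM .
\end{equation}
The second bound holds because the derivative of $N$ along the flow of a field $u$ is the tangential part of $-N_j\nb u_j$.

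Fix a chart. Let $\Delta_j$ and $S_j=\sum_{0\le i\le j}\Delta_i$ be the inhomogeneous Littlewood--Paley operators, here in $x'$. Let $\varphi$ be smooth, even, nonincreasing on $\R_+$, equal to $1$ on $[-1,1]$ and zero outside $[-2,2]$. Define
\[
K_z=\sum_{j\ge0}\varphi(2^jz)\Delta_j,\qquad\rho(\cdot,z)=K_z\eta,\qquad\Phi(x',z)=(x',z+\rho),\qquad J=1+\D_z\rho .
\]
For $0<|z|\le1$, the operator $K_z$ is a convex combination of operators $S_j$ with $2^j\sim|z|^{-1}$. Its kernel $k_z(h)$ has integral one, and both $k_z$ and $z\nb_{h,z}k_z$ are $L^1$-normalized Schwartz functions at scale $|z|$. We write $L^qH^\sigma$ for $L^q_zH^\sigma_{x'}$, and similarly for other spaces. Since $\varphi(2^jz)$ is supported in $|z|\le2^{1-j}$, we have, for $\sigma\ge0$,
\begin{gather}
\norm{K_zf}_{H^{\sigma+1/2}(\R^n)}+\norm{K_zf}_{L^\infty H^\sigma}+\norm{|z|^{1/2}\nb K_zf}_{L^2H^\sigma}\le C\norm f_{H^\sigma},\label{K1}\\
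|\nb\rho|+|z||\nb^2\rho|\le C\eps_0,\qquad\norm{\nb\rho}_{L^\infty B^{1/2}_{\infty,1}}+\norm{\nb\rho}_{L^2W^{1,\infty}}\le C\norm\eta_{B^{3/2}_{\infty,1}} .\label{K2}
\end{gather}
Thus $\Phi$ is a diffeomorphism of $\R^n$. It moves points by at most $C\eps_0R$ and maps $\{z<0\}$ onto $\{x_n<\eta\}$. The gradient becomes $\nb^\Phi=\nb-J^{-1}\nb\rho\,\D_z$.

Let $\chi=\chi_1(x')\chi_2(x_n)$ be a cutoff equal to $1$ on $Q(R)$ and supported in $Q(2R)$. On the boundary we identify it with $\chi_1$. Let $\mathcal E$ be Stein's extension operator, and put
\[
w^\pm=(\chi W^\pm)\circ\Phi,\quad p=(\chi P)\circ\Phi,\quad G=(\nb(\chi P))\circ\Phi,\quad\sW^\pm=(\mathcal EW^\pm)\circ\Phi,\quad V^\pm=\sW^\pm|_{z=0}.
\]
In $Q(5R)\cap\{z\le0\}$ the operator $D^\pm$ becomes $\D_t+U^\pm\cdot\nb$. Omitting the sign, we have
\begin{equation}\label{U}
U'=\sW',\quad JU_n=\sW_n-\D_t\rho-\sW'\cdot\nb'\rho,\quad\D_tJ+\dv(JU)=0,\quad U_n|_{z=0}=0 .
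\end{equation}
The equations in $\{z<0\}$ are
\begin{align}
&(\D_t+U^\mp\cdot\nb)w^\pm+G=\big((W^\mp\cdot\nb\chi)W^\pm+P\nb\chi\big)\circ\Phi,\label{eq.w}\\
&\nb p=G+G_n\nb\rho,\label{eq.p}\\
&J\nb^\Phi\!\cdot w=\dv w+\D_z\rho\,\nb'\!\cdot w'-\nb'\rho\cdot\D_zw'=J\,(W\cdot\nb\chi)\circ\Phi .\label{eq.div}
\end{align}
With $\nu=(-\nb\eta,1)$ and $\tilde a=a/|\nu|=-\D_nP|_\Ga$, the boundary conditions read
\begin{equation}\label{eq.bd}
\D_t\eta=V^\pm\cdot\nu,\qquad p=0,\qquad G_n=-\chi\tilde a\qquad\text{for }z=0,\ |x'|\le5R .
\end{equation}

Let $\La$ be convolution in $x'$ with the kernel of $(1-\Delta_{x'})^{s/2}$, cut off smoothly to $|h|<R$. It differs from $(1-\Delta_{x'})^{s/2}$ by convolution with a Schwartz function. We define
\begin{equation}\label{energy}
E_s=1+\sum_{\rm charts}\Big(\frac12\sum_\pm\int_{z<0}J|\La w^\pm|^2+\int_{\R^{n-1}}\chi^2\tilde a\,|\La\eta|^2\Big)+\sum_\pm[\curl W^\pm]_{s-1}^2,
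\end{equation}
where $[\,\cdot\,]_{s-1}$ is the intrinsic norm \eqref{gag} of $H^{s-1}(\Om)$.

\section{The General $s$-th Order Energy Estimates}\label{sec.en}

In this section the constants in $\lesssim$ may depend on $n$, $s$, the atlas and $\K$. Constants written $C$ depend only on $n$ and $s$. By \eqref{K1} and Lemma \ref{lem.comp}, composition with $\Phi^{\pm1}$ is bounded on $H^\sigma$ up to an additive term $\norm f_{(\alpha)}\norm\eta_{H^s}$, whenever $\sigma=s-\frac12+\alpha$ and $-1\le\alpha\le1$. Here $\norm f_{(\alpha)}$ is the H\"older norm defined in the appendix. In particular,
\[
\norm w_{H^s}+\norm\sW_{H^s}+\norm V_{H^{s-1/2}}\lesssim Y .
\]

\begin{lemma}\label{lem.P}
$\norm P_{H^{s+1/2}(\Om)}+\norm p_{H^{s+1/2}}+\norm G_{H^{s-1/2}}\lesssim Y$.
\end{lemma}

\begin{proof}
Put $Y'=Y+\norm P_{H^{s-1/2}}$ and $f=\Delta(\chi P)$. By \eqref{els} and \eqref{prod} with $\alpha=\alpha'=1/2$, we have $\norm f_{H^{s-3/2}}\lesssim Y'$. Also $\norm f_{(-1)}\lesssim\norm P_{W^{1,\infty}}\lesssim1$. Hence $\norm{f\circ\Phi}_{H^{s-3/2}}\lesssim Y'$. From \eqref{eq.p},
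\[
\Delta p=f\circ\Phi+J^{-1}\nb\rho\cdot\D_zG+\dv(G_n\nb\rho),\qquad G=\nb^\Phi p .
\]
By \eqref{prod}, the last two terms in $\Delta p$ have $H^{s-3/2}$ norm at most
\[
C\eps_0\norm G_{H^{s-1/2}}+C\norm G_{L^\infty}\norm\eta_{H^s},
\]
and $\norm G_{H^{s-1/2}}\le C\norm p_{H^{s+1/2}}+C\norm G_{L^\infty}\norm\eta_{H^s}$. We use the Dirichlet estimate
\[
\norm p_{H^{s+1/2}}\le C\norm{\Delta p}_{H^{s-3/2}}+C\norm p_{L^2}
\]
in the half-space and absorb the term with $\eps_0$. This gives $\norm p_{H^{s+1/2}}\lesssim Y'$, and so $\norm{\chi P}_{H^{s+1/2}}\lesssim Y'$. Adding the charts and the interior estimate, we get $\norm P_{H^{s+1/2}}\lesssim Y'$. Interpolation with $\norm P_{L^2}\lesssim1$ removes the lower order term.
\end{proof}

\begin{lemma}\label{lem.coer}
$Y^2\lesssim E_s\lesssim Y^2$.
\end{lemma}

\begin{proof}
Only the first inequality needs proof. We have $\norm{\chi\eta}_{H^s}\lesssim E_s^{1/2}+\norm\eta_{H^{s-1}}$. By Lemma \ref{lem.chart} and interpolation, $\sum\norm\eta_{H^s}\lesssim E_s^{1/2}$.

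The components of $\D_zw$ are combinations of $\curl w$, $\dv w$ and $\nb'w$. Moreover, $\norm{\nb'w}_{H^{s-1}}\le\delta\norm w_{H^s}+C_\delta\norm w_{L^2H^s}$ for any $\delta>0$. Therefore
\[
\norm w_{H^s}\le C\big(\norm{\curl w}_{H^{s-1}}+\norm{\dv w}_{H^{s-1}}+\norm w_{L^2H^s}\big).
\]
Now $\curl w$ and $\dv w$ differ from $\curl(\chi W)\circ\Phi$ and $\dv(\chi W)\circ\Phi$ by terms $J^{-1}\nb\rho\,\D_zw$. By \eqref{prod}, these have $H^{s-1}$ norm at most $C\eps_0\norm w_{H^s}+C\norm w_{C^{1/2}}\norm\eta_{H^s}$. Lemma \ref{lem.comp} with $\alpha=\pm1/2$ then gives
\[
\norm{\chi W}_{H^s}\lesssim\norm w_{H^s}+\norm\eta_{H^s}\lesssim E_s^{1/2}+\norm W_{H^{s-1}} .
\]
The same bound holds away from $\Ga$ by the interior div-curl estimate. We sum over the charts and interpolate.
\end{proof}

\begin{lemma}\label{lem.U}
Let $\tilde\chi$ be a cutoff equal to $1$ on $Q(3R)$ and supported in $Q(4R)$. Then $\norm{\tilde\chi U}_{L^\infty W^{1,\infty}}\lesssim M$ and $\norm{\tilde\chi U}_{L^2H^s}\lesssim Y$.
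\end{lemma}

\begin{proof}
The bounds are clear for $U'$. The function $e=\D_t\eta-V\cdot\nu$ is bounded and vanishes for $|x'|\le5R$. Hence $K_ze$ and all its $x'$-derivatives are $O(|z|)$ for $|x'|\le4R$. By \eqref{U},
\begin{equation}\label{JU}
JU_n=(\sW-K_zV)\cdot(-\nb'\rho,1)+c_z(V',\nb\eta)-K_ze,
\end{equation}
where $c_z$ is the commutator of \cite{CET},
\[
c_z(f,g)=K_z(f\cdot g)-K_zf\cdot K_zg=\int k_z(h)\big(f(\cdot-h)-K_zf\big)\cdot g(\cdot-h)\,dh .
\]
Each term in \eqref{JU} is $\lesssim\min(M|z|,|z|^{1/2})$. The function $c_z$ has frequencies $\lesssim|z|^{-1}$, and $|\nb^2\rho|\lesssim|z|^{-1}$. This proves the first bound.

For the second, note that $\Delta_kc_z=0$ unless $|z|\lesssim2^{-k}$. Splitting $V'=S_{k-4}V'+(V'-S_{k-4}V')$ gives
\[
\norm{\Delta_kc_z(V',\nb\eta)}_{L^2}\lesssim|z|^{1/2}2^k\sum_{|l-k|\le3}\norm{\Delta_l\eta}_{L^2}+\norm{V-S_{k-4}V}_{L^2}.
\]
Thus $\norm{c_z(V',\nb\eta)}_{L^2H^s}\lesssim\norm\eta_{H^s}+\norm V_{H^{s-1/2}}\lesssim Y$. Also $\norm{\sW-K_zV}_{L^2H^s}\lesssim Y$. Finally, if $|f|\lesssim|z|^{1/2}$ and $F$ is smooth, then \eqref{prod} for fixed $z$ and \eqref{K1} give
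\[
\norm{fF(\nb\rho)}_{L^2H^s}\lesssim\norm f_{L^2H^s}+\norm{|z|^{1/2}\nb\rho}_{L^2H^s}\lesssim\norm f_{L^2H^s}+Y .
\]
This takes care of the factors $\nb'\rho$ and $J^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.energy}]
It remains to estimate $dE_s/dt$. Let $\cO$ denote a term whose $L^2$ norm, on $\{-1<z<0\}$ or on $\{z=0\}$, is $\lesssim\M Y$. Note that $\La w$ is supported in $Q(3R)$.

\emph{Step 1: the differentiated equations.} Apply $\La$ to \eqref{eq.w}. Lemmas \ref{lem.P} and \ref{lem.U}, and \eqref{com1} with $\alpha=1$ for fixed $z$, give
\begin{equation}\label{Lw}
(\D_t+U^\mp\cdot\nb)\La w^\pm+\La G=\cO .
\end{equation}
Next apply $\La$ to \eqref{eq.p}. Since $\int_0^1\omega_G(r)r^{-3/2}dr\lesssim\M$, we get from \eqref{K2} and \eqref{com2} with $\alpha=\alpha'=1/2$ that
\[
\La G+\nb\rho\,\La G_n=\nb\La p-G_n\nb K_z\La\eta+\cO .
\]
Let $G_0=G_n|_{z=0}$. For fixed $z$, Minkowski's inequality yields
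\begin{align*}
\norm{\nb K_z(G_0\La\eta)-G_n\nb K_z\La\eta}_{L^2_{x'}}&\le\norm{\La\eta}_{L^2}\int|\nb k_z(h)|\,\omega_G(|h|+|z|)\,dh\\
&\lesssim Y|z|^{-1}\omega_G(|z|).
\end{align*}
The $L^2(-1,0)$ norm of the right side is $\lesssim Y\int_0^1\omega_G(r)r^{-3/2}dr\lesssim\M Y$. Put $\dot p=\La p-K_z(G_0\La\eta)$. We have shown that $\La G+\nb\rho\,\La G_n=\nb\dot p+\cO$. Together with \eqref{eq.bd}, \eqref{K1} and Lemma \ref{lem.P}, this gives
\begin{equation}\label{pdot}
\La G=\nb^\Phi\dot p+\cO,\qquad\dot p|_{z=0}=\chi\tilde a\La\eta,\qquad\norm{\dot p}_{L^2H^{1/2}}+\norm{\dot p}_{L^\infty L^2}\lesssim Y .
\end{equation}

\emph{Step 2: the divergence.} By \eqref{eq.div},
\[
J\nb^\Phi\!\cdot\La w=\La\big(J\,(W\cdot\nb\chi)\circ\Phi\big)-[\La,\D_z\rho]\nb'\!\cdot w'+[\La,\nb'\rho]\cdot\D_zw' .
\]
The first term has $L^2H^{-1/2}$ norm $\lesssim Y$. By \eqref{com1}, each commutator is the sum of a term $\La T_{\nb w}\nb\rho$ and a remainder. The former has $L^2H^{-1/2}$ norm $\lesssim MY$. The remainder has $L^1L^2$ norm $\lesssim\norm{\nb\rho}_{L^2W^{1,\infty}}\norm{\nb w}_{L^2H^{s-1}}\lesssim\M Y$. Hence $|\int\dot p\,J\nb^\Phi\!\cdot\La w|\lesssim\M Y^2$. Using \eqref{U}, \eqref{Lw} and \eqref{pdot}, and integrating by parts, we obtain
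\begin{equation}\label{bulk}
\frac d{dt}\frac12\sum_\pm\int J|\La w^\pm|^2=-\sum_\pm\int_{z=0}\chi\tilde a\,\La\eta\;\La w^\pm\cdot\nu+O(\M Y^2).
\end{equation}

\emph{Step 3: the boundary term.} On $z=0$ we have $\chi\D_t\eta=w_n-w'\cdot\nb\eta$, and $[\La,\chi]\D_t\eta=\cO$ because $\norm{V\cdot\nu}_{H^{s-1}}\lesssim Y$. Apply \eqref{com2} with $f=w'$, $\alpha=1$ and $g=\nb\eta$, $\alpha'=1/2$. This gives
\[
\La w^\pm\cdot\nu=\chi\big(\D_t+(V^\pm)'\cdot\nb'\big)\La\eta+\cO .
\]
The two operators on the right add up to $2D_t$. So the right side of \eqref{bulk} equals
\[
-\int\chi^2\tilde a\,D_t|\La\eta|^2+O(\M Y^2)=-\frac d{dt}\int\chi^2\tilde a\,|\La\eta|^2+O(\M Y^2).
\]
Here we used $|\nb'V|\lesssim M$ and $|D_t\tilde a|=|\D_nD_tP-\D_nv\cdot\nb P|\lesssim\M$.

\emph{Step 4: the curl.} Write $s-1=k+\sigma$ with $k$ an integer and $0\le\sigma<1$. For $|\gamma|\le k$, the function $D^\mp\D^\gamma\curl W^\pm$ is a sum of products $\nb^{i+1}W\,\nb^{j+1}W$ with $i+j=|\gamma|$. Its $H^\sigma$ norm is $\lesssim MY$, by \eqref{prod} if $\sigma>0$ and by the Gagliardo--Nirenberg inequality if $\sigma=0$. We differentiate \eqref{gag} along the flow of $W^\mp$ and use \eqref{flow} for the denominator. This gives $|\frac d{dt}[\curl W^\pm]^2_{s-1}|\lesssim MY^2$. Lemma \ref{lem.coer} completes the proof.
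\end{proof}

\section{Pointwise Estimates for the Dirichlet Problem}\label{sec.ell}

Let $\Om$ be smooth and adapted. In this section the constants $C$ and the small radius $r_*\le1/2$ depend only on $n$ and the atlas. For $x\in\overline\Om$ let $\Om(x,r)=\{y\in\overline\Om:|y-x|\le r\}$. For $r\le r_*$ this set contains a ball of radius $r/4$. Define
\begin{gather*}
\beta(r)=\frac1r\sup_{x\in\Ga}\ \inf_{|e|=1}\ \sup_{y\in\Ga,\,|y-x|\le r}|(y-x)\cdot e|,\\
\pi_u(r)=\frac1r\sup_x\inf_{\ell\text{ affine}}\norm{u-\ell}_{L^\infty(\Om(x,r))},\qquad A_u(r)=\frac1r\sup_x\operatorname*{osc}_{\Om(x,r)}u .
\end{gather*}
We also need two weak quantities. In both, $\phi$ ranges over functions with compact support in $\Om\cap\Om(x,r)$ for some $x\in\overline\Om$:
\begin{align*}
o_f(r)&=\sup\Big\{\Big|\int f\phi\Big|:\ \int\phi=0,\ |\nb\phi|\le r^{-n-1}\Big\},\\
\kappa_f(r)&=r\sup\Big\{\Big|\int f\phi\Big|:\ |\nb^k\phi|\le r^{-n-k}\text{ for }0\le k\le3\Big\}.
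\end{align*}
Each of these functions of $r$ is nondecreasing after multiplication by a fixed power of $r$. We may therefore pass between sums over geometric sequences and integrals in $dr/r$. From the definitions,
\begin{equation}\label{elem}
\pi_u\le A_u,\qquad o_f\le C\omega_f,\qquad o_{\nb u}\le C\pi_u,\qquad\kappa_{\dv F}\le C\omega_F .
\end{equation}
For continuous $f$ and $r\le r_*$ we also have
\begin{equation}\label{chain}
\omega_f(r)\le C\int_0^{Cr}o_f(\vr)\frac{d\vr}\vr .
\end{equation}
Indeed, work in a chart, or in any coordinates away from $\Ga$. Let $f_\vr(x)$ be a smooth average of $f$ over the ball with center $x-\vr e_n$ and radius $\vr/4$. Then $|f_\vr(x)-f_{\vr/2}(x)|$ and, for $|x-y|\le\vr$, $|f_\vr(x)-f_\vr(y)|$ are at most $Co_f(C\vr)$. Summing over $\vr=2^{-j}r$ gives \eqref{chain}.

Next let $r_j=\theta^jr_0$ with $r_0\le r_*$ and $\theta<1$. The best affine approximations of $u$ on $\Om(x,r_j)$ and $\Om(x,r_{j+1})$ have gradients that differ by at most $C\theta^{-1}\pi_u(r_j)$. Hence
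\begin{equation}\label{slope}
A_u(r_j)\le\frac C{r_0}\norm u_{L^\infty}+\frac C\theta\sum_{i<j}\pi_u(r_i),\qquad\norm{\nb u}_{L^\infty}\le\sup_jA_u(r_j).
\end{equation}

\begin{lemma}\label{lem.flat}
Let $u\in C^1(\overline\Om)$ vanish on $\Ga$, and let $r\le r_*$. Suppose that on each set $\Om(x,r)$ there is a continuous $u_0$ such that $|u_0|\le r\mu$ and $u-u_0$ is harmonic in the interior. Then, for $0<\theta\le1/32$,
\begin{equation}\label{rec}
\pi_u(\theta r)\le C\theta\,\pi_u(r)+C\theta^{-1}\big(\beta(r)A_u(r)+\mu\big).
\end{equation}
\end{lemma}

\begin{proof}
Rescale so that $r=1$. Write $\pi,A,\beta$ for the values at this scale, and put $e=\beta A+\mu$. Since $\pi_u(\theta)\le A/\theta$, we may assume that $\beta$ is smaller than a dimensional constant. We must approximate $u$ on $\Om(x,\theta)$. If $\operatorname{dist}(x,\Ga)\ge1/16$, we apply Taylor's formula and interior estimates to $u-u_0-\ell$, where $\ell$ is the best affine approximation on $\Om(x,1)$.

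Otherwise, put the origin at a nearest boundary point, and let $\mathbb B_\vr$ be the ball of radius $\vr$ about it. Rotate so that $\Ga\cap\mathbb B_1\subset\{|y_n|\le\beta\}$. Both $\Om$ and its complement fill at least a third of $\mathbb B_1$. So we may assume that, within $\mathbb B_1$,
\[
\{y_n<-\beta\}\subset\Om\subset\{y_n\le\beta\}.
\]
Let $\ell$ be the best affine approximation on $\Om(0,1)$. Then $|\nb\ell|\le CA$, and $|\ell|\le\pi$ on $\Ga\cap\mathbb B_1$. Each vertical line with $|y'|\le1/2$ meets $\Ga\cap\mathbb B_1$. Hence $|\ell-\alpha y_n|\le C(\pi+\beta A)$ in $\mathbb B_1$, where $\alpha=\D_n\ell$. The harmonic function $h=u-u_0-\alpha y_n$ therefore satisfies
\[
|h|\le C(\pi+e)\ \text{ in }\Om\cap\mathbb B_1,\qquad|h|\le Ce\ \text{ on }\Ga\cap\mathbb B_1 .
\]
Let $\phi$ be the bounded harmonic function in $\mathbb B_1\cap\{y_n<\beta\}$ that equals $0$ on the flat part of the boundary and $1$ on the spherical part. Then $|h|\le Ce+C(\pi+e)\phi$ by the maximum principle, and $\phi\le C(\beta-y_n)$ in $\mathbb B_{3/4}$. Since $\beta\pi\le e$, it follows that $|h|\le Ce$ on $\overline\Om\cap\mathbb B_{3/4}\cap\{y_n\ge-\beta\}$.

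Let $H\subset\Om$ be the lower half-ball with center $-\beta e_n$ and radius $1/2$. Let $h_1$ be the bounded harmonic function in $H$ that equals $h$ on the spherical part and $0$ on the flat part. Then $|h-h_1|\le Ce$ in $H$. After odd reflection, $|\nb h_1|+|\nb^2h_1|\le C(\pi+e)$ in $\mathbb B_{1/3}$. In particular $|h_1|\le Ce$ in $\mathbb B_{1/4}\cap\{|y_n|\le\beta\}$. Thus
\[
|u-\alpha y_n-h_1|\le Ce\quad\text{in }\overline\Om\cap\mathbb B_{1/4}.
\]
Taylor's formula for $h_1$ at $x$ gives \eqref{rec}.
\end{proof}

\begin{lemma}\label{lem.dini}
Suppose that $\int_0^1\beta(r)\,dr/r\le D$. If $u$ is smooth and vanishes on $\Ga$, then
\[
\norm{\nb u}_{L^\infty}+\int_0^2\pi_u(r)\frac{dr}r\le C(D)\int_0^1\kappa_{\Delta u}(r)\frac{dr}r .
\]
\end{lemma}

\begin{proof}
Call the last integral $I$. By \eqref{rych}, $\Delta u$ has a compactly supported extension whose $B^{-1}_{\infty,1}(\R^n)$ norm is at most $CI$. Its Newtonian potential $u_*$ lies locally in $B^1_{\infty,1}$, so that
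\[
\norm{u_*}_{L^\infty(\Om)}+\int_0^1\pi_{u_*}(r)\frac{dr}r\le CI .
\]
The maximum principle gives $\norm u_{L^\infty}\le CI$. Lemma \ref{lem.flat} applies with $u_0=u_*-\ell$ for a suitable affine $\ell$, and $\mu=\pi_{u_*}(r)$. Fix $\theta$ with $C\theta\le1/2$ in \eqref{rec}. Put $r_j=\theta^jr_*$ and $\Sigma_j=\sum_{i\le j}\pi_u(r_i)$. Summing \eqref{rec} and using \eqref{slope}, we get
\[
\Sigma_{j+1}\le CI+C\sum_{i\le j}\beta(r_i)(I+\Sigma_i).
\]
The discrete Gronwall inequality gives $\Sigma_j\le C(D)I$. Now \eqref{slope} bounds $\nb u$, and hence also $\pi_u(r)$ for $r\ge r_*$.
\end{proof}

For the pressure we use the classical singular integral bound
\begin{equation}\label{CZ}
\norm{\D_i\D_j\Delta^{-1}\Theta}_{L^\infty}\le C\norm\Theta_{L^\infty}+C\int_0^r\omega_\Theta(\vr)\frac{d\vr}\vr,
\end{equation}
which holds when $\Theta$ is supported in a ball of radius $r$.

\begin{lemma}\label{lem.source}
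The pressure satisfies the hypothesis of Lemma \ref{lem.flat} with
\[
\mu=\frac Cr\Big(\int_0^{Cr}\omega_W(\vr)\frac{d\vr}\vr\Big)^2 .
\]
\end{lemma}

\begin{proof}
Extend $W$ to the ball of radius $2r$ about $x$, keeping it constant on vertical lines above $\Ga$. The extension has modulus of continuity at most $\omega_W(2\vr)$. Let $\zeta$ be a standard cutoff supported in this ball and equal to $1$ on the ball of radius $r$. Put
\[
\Theta_{ij}=\zeta\,\big(W_i^+-W_i^+(x)\big)\big(W_j^--W_j^-(x)\big).
\]
Since $\dv W^\pm=0$, we have $\Delta P=-\D_i\D_j\Theta_{ij}$ in the interior of $\Om(x,r)$. Take $u_0=-\D_i\D_j\Delta^{-1}\Theta_{ij}$ and use \eqref{CZ}.
\end{proof}

\section{Estimates of the Free Surface and the Pressure}\label{sec.surf}

In this section we assume (i)--(iii) of Theorem \ref{thm.main}, and we fix $s>n/2+1$.

We have $\D_t\nb X=(\nb v\circ X)\nb X$, so by (iii) $\nb X$ converges uniformly as $t\to T$. The mean of $X$ converges by conservation of energy. Thus $X(t,\cdot)$ has a limit in $C^1(\overline\Om_0)$ with Jacobian one. By (ii) the limit is an embedding. Choose an atlas to which its image is strictly adapted. Then $\Om_t$ is adapted for all $t$ close to $T$. Constants $C$ in this section depend only on $n$, this atlas and $c_0$.

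Let $\delta>0$ be small. Choose $t_0<T$ such that $\Om_t$ is adapted for $t\ge t_0$ and
\[
\int_{t_0}^TM\,dt\le\delta .
\]
By \eqref{flow}, the flows of $W^\pm$ change distances by at most a factor $2$ on $[t_0,T)$. Transporting the test function in the definition of $o_f$, we obtain, for $t_0\le t'\le t$,
\begin{equation}\label{transport}
D^\pm f=g\quad\Longrightarrow\quad o_f(r,t)\le Co_f(2r,t')+C\int_{t'}^to_g(2r,t'')\,dt'' .
\end{equation}
The next lemma is where the Taylor sign condition enters.

\begin{lemma}\label{lem.obs}
If $r\le r_*$, $\tau\ge0$ and $t-\tau-\sqrt r\ge t_0$, then
\begin{equation}\label{obs}
\beta(r,t)\le C\int_{t-\tau-\sqrt r}^{t-\tau}M\,dt'+\frac Cr\int_{t-\tau}^t\omega_W(2r,t')\,dt' .
\end{equation}
\end{lemma}

\begin{proof}
Let $I=[t-\tau-\sqrt r,t-\tau]$ and $e=\int_IM\le\delta$. Choose $s_1$ in the first third of $I$ and $s_2$ in the last third so that $M(s_i)\le3e/\sqrt r$. Let $x(\cdot)$ and $y(\cdot)$ be boundary trajectories of $W^-$ whose distance at time $t-\tau$ is at most $4r$. Let $N_x,N_y$ be the normals there at that time. Since $D^-W^+=aN$ on the boundary,
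\[
\xi_x:=W^+(s_2,x(s_2))-W^+(s_1,x(s_1))=\int_{s_1}^{s_2}(aN)(t',x(t'))\,dt' .
\]
By \eqref{flow} and the positivity of $a$,
\[
\xi_x=\alpha_x\big(N_x+O(e)\big),\qquad\alpha_x=\int_{s_1}^{s_2}a(t',x(t'))\,dt'\ge c_0\sqrt r/3 .
\]
The same holds for $y$. On the other hand,
\[
|\xi_x-\xi_y|\le Cr\big(M(s_1)+M(s_2)\big)\le C\sqrt r\,e .
\]
Therefore $|N_x-N_y|\le Ce+2|\xi_x-\xi_y|/|\xi_x|\le Ce$. Integrating along the graph, we find that $|(y-x)\cdot N_x|\le Cre$ at time $t-\tau$, whenever $|y-x|\le2r$ at that time. This applies to any two boundary trajectories whose distance at time $t$ is at most $r$. Between $t-\tau$ and $t$, the vector $y-x$ changes by at most $\int_{t-\tau}^t\omega_W(2r,t')\,dt'$. Using the fixed direction $N_x$ in the definition of $\beta(r,t)$ gives \eqref{obs}.
\end{proof}

Fix $t_1\in(t_0,T)$, and fix $r_0\le r_*$ with $2\sqrt{r_0}\le t_1-t_0$. For a large constant $\lambda$, define
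\begin{gather*}
\psi(u)=\min\big\{(\lambda u)^{1/2},\,1,\,u^{-3/2}\big\},\\
m(r,t)=\delta\min\Big\{\Big(\frac r{r_0}\Big)^{1/2},\Big(\frac{r_0}r\Big)^{1/4}\Big\}+\int_{t_0}^tM(t')\,\psi\Big(\frac{t-t'}{\sqrt r}\Big)\,dt' .
\end{gather*}
We have $k^{-3/2}\psi(u)\le\psi(ku)\le k^{1/2}\psi(u)$ for $k\ge1$. Also $\psi(u)\le C\psi(u+h)$ for $0\le h\le2$, and $\psi\ge1/3$ on $[1/\lambda,2]$. Consequently, as long as all times lie in $[t_0,T)$,
\begin{gather}
m\le2\delta,\qquad(\vr/r)^{3/4}m(r,t)\le m(\vr,t)\le(r/\vr)^{1/4}m(r,t)\quad\text{for }\vr\le r,\label{m1}\\
m(r,t')\le Cm(r,t)\quad\text{for }0\le t-t'\le2\sqrt r,\qquad\int_{t-2\sqrt r}^{t-\sqrt r/\lambda}M\,dt'\le3m(r,t).\label{m2}
\end{gather}
Moreover,
\[
\int_r^\infty\psi\Big(\frac{t-t'}{\sqrt\vr}\Big)\frac{d\vr}\vr=2\int_0^{(t-t')/\sqrt r}\psi(u)\frac{du}u\le2\log\lambda+6 .
\]
Hence $\int_r^\infty m(\vr,t)\,d\vr/\vr$ is nondecreasing in $t$, and for large $\lambda$
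\begin{equation}\label{m3}
\int_0^\infty m(\vr,t)\frac{d\vr}\vr\le3\delta\log\lambda .
\end{equation}

\begin{proposition}\label{prop.main}
If $\delta$ is small enough and then $\lambda$ is large enough, there is a constant $C_*$ such that, for $t_1\le t<T$ and $0<r\le r_0$,
\[
\K(t)\le C_*,\qquad\beta(r,t)+\pi_P(r,t)+r^{-1/2}\omega_W(r,t)\le C_*m(r,t).
\]
\end{proposition}

\begin{proof}
We will choose $C_0\ge2$ and $C_1,C_2\ge1$ depending only on $n$, the atlas and $c_0$. We then require
\begin{equation}\label{delta}
2C_0^2\delta\le1,\qquad3C_2\delta\le\frac1{n+2}.
\end{equation}
The constant $\lambda$ is chosen last and may depend on the solution. Under \eqref{delta}, the constants $C$ below are independent of $C_0$, $\delta$ and $\lambda$. Those used to define $C_1$ and $C_2$ are also independent of $C_1$ and $C_2$.

Put $\vartheta=(n+1)/(n+2)$ and
\[
b(r,t)=\lambda^\vartheta\exp\Big(C_2\int_r^\infty m(\vr,t)\frac{d\vr}\vr\Big),\qquad F(r,t)=\sqrt{r\,b(r,t)}\;m(r,t).
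\]
The weight $b$ will bound the slope of $P$ at scale $r$. It is nonincreasing in $r$ and nondecreasing in $t$. By \eqref{m1}, \eqref{m3} and \eqref{delta}, we have $b(\vr,t)\le(r/\vr)^{1/4}b(r,t)$ for $\vr\le r$, and
\begin{equation}\label{bF}
\lambda^\vartheta\le b\le\lambda,\qquad(\vr/r)^{5/4}F(r,t)\le F(\vr,t)\le(\vr/r)^{1/8}F(r,t).
\end{equation}
Assume that, for some $t^*\in[t_1,T)$,
\begin{equation}\label{H}
\omega_W(r,t)\le C_0F(r,t)\qquad\text{for all }r>0,\ t_0\le t\le t^* .
\end{equation}
We will improve $C_0$ to $C_0/2$.

\emph{Step 1: early times and large scales.} We claim that, for large $\lambda$,
\begin{equation}\label{easy}
\omega_W\le F\quad\text{and}\quad\pi_P\le bm\qquad\text{if }t\le t_1\text{ or }r\ge r_0 .
\end{equation}
For $r\le r_0$ we have $F\ge\delta\lambda^{\vartheta/2}r$ and $bm\ge\delta\lambda^\vartheta r$. For $r\ge r_0$ we have $F\ge\delta\lambda^{\vartheta/2}r_0^{1/2}$ and $rbm\ge\delta\lambda^\vartheta r_0$. Since the solution is smooth on $[t_0,t_1]$, the claim holds there without using \eqref{H}.

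For later times, \eqref{H} gives $\omega_W(r)\le\sqrt{\lambda r}$. Hence $\norm W_{L^\infty}\le Cr^{-n/2}\norm W_{L^2}+\sqrt{\lambda r}$ for $r\le r_*$, and we take $r=\lambda^{-1/(n+1)}$. Apply \eqref{CZ} to a compactly supported extension $\Theta$ of $W^+\otimes W^-$, for which $\omega_\Theta(r)=O(\min(\lambda^{n/(n+1)},\lambda\sqrt r))$. By \eqref{els} and the maximum principle, we obtain
\begin{equation}\label{sup}
\norm W_{L^\infty}^2+\norm P_{L^\infty}=O\big(\lambda^{n/(n+1)}\log\lambda\big)=o(\lambda^\vartheta)\qquad\text{as }\lambda\to\infty,
\end{equation}
uniformly in $t$ and $t^*$. Since $\omega_W\le2\norm W_{L^\infty}$ and $r\pi_P\le\norm P_{L^\infty}$, this proves \eqref{easy}.

In Steps 2--4 we let $t_1\le t\le t^*$.

\emph{Step 2: the surface.} For $r\le r_0$, take $\tau=\sqrt r/\lambda$ in \eqref{obs}. By \eqref{m2}, \eqref{bF} and \eqref{H},
\begin{equation}\label{beta}
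\beta(r,t)\le Cm(r,t)+CC_0\lambda^{-1/2}m(r,t)\le Cm(r,t).
\end{equation}

\emph{Step 3: the pressure.} By \eqref{H} and \eqref{bF}, the number $\mu$ in Lemma \ref{lem.source} satisfies
\[
\mu\le CC_0^2\,bm^2\le Cbm .
\]
Let $r_j=\theta^jr_0$, and let $b_j,m_j$ be the values of $b,m$ at $(r_j,t)$. We prove by induction that
\begin{equation}\label{ind}
\pi_P(r_j)\le C_1b_jm_j,\qquad A_P(r_j)\le b_j .
\end{equation}
For $j=0$ this follows from \eqref{easy} and \eqref{sup}. Suppose it holds up to $j$. Then \eqref{rec}, \eqref{beta} and \eqref{m1} give
\[
\pi_P(r_{j+1})\le(C\theta C_1+C\theta^{-1})b_jm_j\le(C\theta^{1/4}C_1+C\theta^{-7/4})b_{j+1}m_{j+1}.
\]
Fix $\theta\le1/32$ with $C\theta^{1/4}\le1/2$, and put $C_1=2C\theta^{-7/4}$. The first bound in \eqref{ind} follows for $j+1$. By the definition of $b$,
\[
b_{i+1}-b_i=C_2\int_{r_{i+1}}^{r_i}bm\,\frac{d\vr}\vr\ge\frac{C_2}3\,b_im_i .
\]
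So \eqref{slope} and \eqref{sup} give
\[
A_P(r_{j+1})\le\lambda^\vartheta+\frac{3CC_1}{\theta C_2}(b_{j+1}-b_0)\le b_{j+1},
\]
if we put $C_2=3CC_1/\theta$. This proves \eqref{ind}. Combining it with \eqref{easy} and \eqref{slope}, we get
\begin{equation}\label{pi}
\pi_P(r,t)\le Cb(r,t)m(r,t)\qquad\text{for all }r>0,\ t_0\le t\le t^*,
\end{equation}
and $\norm{\nb P}_{L^\infty}\le\lambda$ for $t_1\le t\le t^*$.

\emph{Step 4: the fields.} Let $r\le r_0$ and $\tau=\sqrt{r/b(r,t)}$, so that $\sqrt r/\lambda\le\tau\le\sqrt r$. By \eqref{m2}, there is $t'\in[t-2\tau,t-\tau]$ with $M(t')\le3m(r,t)/\tau$. Apply \eqref{transport} to \eqref{els} on $[t',t]$. Using \eqref{elem}, \eqref{pi}, \eqref{m2} and the monotonicity of $b$, we get
\[
o_W(r,t)\le C\frac r\tau\,m(r,t)+C\tau\,b(r,t)m(r,t)\le CF(r,t).
\]
For $r\ge r_0$ the same bound follows from \eqref{easy}. By \eqref{chain}, \eqref{bF} and \eqref{easy}, we conclude that $\omega_W\le CF$ for all $r>0$. We fix $C_0$ to be twice this last constant.

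\emph{Step 5: continuity.} By Step 1, \eqref{H} holds for $t^*=t_1$. On a compact subinterval of $[t_1,T)$, the function $M\ge1$ is uniformly continuous. There \eqref{m2} gives $\sqrt r\,M(t)\le Cm(r,t)$ for all sufficiently small $r$. For these $r$ we have $\omega_W\le CrM\le F$, without using \eqref{H}. Since $F$ increases in $r$, \eqref{H} is equivalent to
\[
|W(t,x)-W(t,y)|/F(|x-y|,t)\le C_0\qquad\text{for all }x\ne y .
\]
This quotient is uniformly continuous on the set where $|x-y|$ is bounded below. The improved bound thus extends \eqref{H} to all of $[t_0,T)$. The proposition follows from \eqref{H}, \eqref{sup}, \eqref{beta} and Step 3.
\end{proof}

\section{Justification of the A Priori Bounds}\label{sec.just}

Fix $\eps\in(0,1/2)$ with $\eps<s-n/2-1$. The symbol $\lesssim$ has the same meaning as in Section \ref{sec.en}. By Lemma \ref{lem.P} and Sobolev embedding,
\begin{equation}\label{sob}
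\norm W_{C^{1,\eps}}+\norm\eta_{C^{1,1/2+\eps}}+\norm P_{C^{1,1/2+\eps}}\lesssim Y,\qquad\beta(r)+\pi_P(r)\lesssim Yr^{1/2+\eps}.
\end{equation}
Put $Z^\pm=\nb_BW^\pm$ and $Z=(Z^+,Z^-)$. From \eqref{els},
\begin{equation}\label{Z}
D_tW^\pm=-\nb P\pm Z^\pm,\qquad D^\mp Z^\pm=-\nb(\nb_BP)+\D_kP\,\nb B_k .
\end{equation}

\begin{lemma}\label{lem.q}
Let $q=D_tP$ or $q=\nb_BP$. Then $q=0$ on $\Ga$, and for $r\le1$,
\[
\kappa_{\Delta q}(r)\lesssim Y^3r^\eps,\qquad\kappa_{\Delta q}(r)\lesssim M\big(1+\norm W_{B^{1/2}_{\infty,1}}+o_Z(r)\big).
\]
\end{lemma}

\begin{proof}
The boundary condition holds because $D_t$ and $\nb_B$ are tangential. For vector fields $u^1,\dots,u^k$, define the null form
\[
\N_k(u^1,\dots,u^k)=\sum_{\varsigma}\operatorname{sgn}(\varsigma)\,\D_{i_1}u^1_{i_{\varsigma(1)}}\cdots\D_{i_k}u^k_{i_{\varsigma(k)}},
\]
where $\varsigma$ runs over the permutations of $\{1,\dots,k\}$. By antisymmetry, $\N_k$ is the divergence of a multilinear expression in which any one chosen argument is undifferentiated and each other argument carries one derivative. For divergence-free fields, the permutations with a fixed point contribute nothing.

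Let $(\mathcal V,u)$ be $(D_t,v)$ or $(\nb_B,B)$, so that $[\mathcal V,\D_i]=-\D_iu_k\D_k$. Applying $\mathcal V$ to the equation for $\Delta P$ gives
\begin{equation}\label{Dq}
\Delta q=\D_i\big((\D_iu_k+\D_ku_i)\D_kP\big)-\sum_\pm\D_i\big(\mathcal VW^\pm_j\,\D_jW_i^\mp\big)+\N_3(u,W^+,W^-).
\end{equation}
By \eqref{sob} and \eqref{Z}, this is the divergence of a field with $C^\eps$ norm $\lesssim Y^3$. The first bound follows from \eqref{elem}.

For the second, put $D=1+\norm W_{B^{1/2}_{\infty,1}}$. We claim that in $\Om$
\begin{equation}\label{null}
\N_2(B,W^\pm)=\dv F_2,\quad\N_3(u,W^+,W^-)=\dv F_3,\qquad|F_2|\lesssim D,\quad|F_3|\lesssim MD .
\end{equation}
These are Jacobian estimates of the type in \cite{BN}. Let $\overline W=\mathcal EW$. Write each null form as the telescoping sum of the differences between its values on $S_j\overline W$ and $S_{j-1}\overline W$, where $S_j$ now acts on $\R^n$. In each resulting term one argument is a block $\Delta_j\overline W$, and we leave that argument undifferentiated. Since $\norm{\nb S_j\overline W}_{L^\infty}\lesssim\min(2^{j/2},M)$, summation in $j$ gives \eqref{null}.

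By \eqref{Z} and \eqref{null}, all terms of \eqref{Dq} are divergences of fields of size $\lesssim MD$, except for $\D_i(Z_j^\pm\D_jW_i^\mp)$. Let $\phi$ be a test function for $\kappa(r)$ supported in $\Om(x,r)$, and put $\widetilde W=W^\mp-W^\mp(x)$. Two integrations by parts give
\[
\int\phi\,\D_i(Z_j^\pm\D_jW_i^\mp)=\int Z_j^\pm\,\widetilde W_i\,\D_i\D_j\phi+\int(\dv Z^\pm)\,\widetilde W_i\,\D_i\phi .
\]
The function $\widetilde W_i\D_i\D_j\phi$ has mean zero because $\dv\widetilde W=0$, and its gradient is $\lesssim Mr^{-n-2}$. So the first integral is $\lesssim Mr^{-1}o_Z(r)$. In the second, $\dv Z^\pm=-\N_2(B,W^\pm)=-\dv F_2$. One more integration by parts shows that it is $\lesssim MDr^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.apriori}]
Constants here depend on $n$, $s$, the atlas, $Y_0$ and $c_0$. At $t=0$, Sobolev embedding gives $\beta(r)\le Cr^{1/2}$ and $\kappa_{\Delta P}(r)\le Cr$. So Lemma \ref{lem.dini} gives a bound $\K(0)\le\K_0$.

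Suppose that on $[0,t]$ the domains are adapted, $a>0$, $\K\le2\K_0$ and $E_s\le2E_s(0)$. Then $Y\le C$ by Theorem \ref{thm.energy}. By \eqref{sob}, Lemma \ref{lem.dini} and the first bound of Lemma \ref{lem.q}, we also have $\M\le C$. Hence $E_s(t)\le e^{Ct}E_s(0)$.

For $t\le1$, the flows of $v$ and $W^\pm$ are within $Ct$ of the identity in $C^1$. Moreover $|D_t\nb P|+\norm{D^\mp W^\pm}_{C^{1/2}}\le C$. Integrating along the flows gives $a\ge c_0-Ct$ and, for small $t$, $\K(t)\le\K_0+Ct$. All the assumptions are therefore improved for $t\le\mathcal T$ if $\mathcal T$ is small, and the theorem follows by continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Fix $s>n/2+1$ and the parameters of Proposition \ref{prop.main}. For $t^*\in(t_1,T)$, put
\[
L=\log\Big(e+\sup_{t_1\le t\le t^*}Y(t)\Big).
\]
Constants may now depend on the solution, but not on $t^*$. By Proposition \ref{prop.main} and \eqref{m3},
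\[
\K+\int_0^1\beta(r)\frac{dr}r+\norm W_{B^{1/2}_{\infty,1}}\le C\qquad\text{on }[t_1,T).
\]

Let $\Sigma(t)=\int_0^1o_Z(r,t)\,dr/r$, which is locally bounded on $[t_1,T)$. In Lemma \ref{lem.q}, use the first bound for $r\le e^{-3L/\eps}$ and the second for larger $r$. Lemma \ref{lem.dini} then gives, on $[t_1,t^*]$,
\begin{equation}\label{qbound}
\norm{\nb q}_{L^\infty}+\int_0^2\pi_q(r)\frac{dr}r\le CM(L+\Sigma),\qquad q\in\{D_tP,\nb_BP\}.
\end{equation}
The field $g=\D_kP\,\nb B_k$ satisfies $o_g(r)\le C\min(M,Y^2r^\eps)$, so $\int_0^2o_g\,dr/r\le CML$. Apply \eqref{transport} to the second equation in \eqref{Z}, and integrate in $dr/r$. By \eqref{elem} and \eqref{qbound},
\[
\Sigma(t)\le C+C\int_{t_1}^tM(L+\Sigma)\,dt' .
\]
Gronwall's inequality gives $\Sigma\le CL$. Returning to \eqref{qbound}, we obtain
\begin{equation}\label{DtP}
\norm{\nb D_tP}_{L^\infty}\le CML\qquad\text{on }[t_1,t^*].
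\end{equation}

We turn to the other terms of $\M$. For small $h$, the definition of $\beta$ implies
\[
|\eta(x'+h)+\eta(x'-h)-2\eta(x')|\le C|h|\beta(2|h|)+C|h|^2 .
\]
We use the characterization of $B^{3/2}_{\infty,1}$ by second differences for $\eta$, and \eqref{elem}--\eqref{chain} for $\nb P$. With $r_L=r_0e^{-L/\eps}$, this gives
\begin{equation}\label{rest}
\norm\eta_{B^{3/2}_{\infty,1}}+\int_0^1\omega_{\nb P}\frac{dr}{r^{3/2}}\le C+C\int_0^{r_0}(\beta+\pi_P)\frac{dr}{r^{3/2}}\le C+C\int_{r_L}^{r_0}\frac{m(r,t)}{\sqrt r}\frac{dr}r .
\end{equation}
In the last step we used \eqref{sob} for $r\le r_L$ and Proposition \ref{prop.main} for $r\ge r_L$. By \eqref{DtP} and \eqref{rest}, for $t_1\le t_2\le t^*$,
\[
\int_{t_2}^{t^*}\M\,dt\le C\gamma(t_2)L,\qquad\gamma(t_2)=\int_{t_2}^TM\,dt+\sup_{r\le r_0}\int_{t_2}^T\frac{m(r,t)}{\sqrt r}\,dt,
\]
with $C$ independent of $t_2$. Since $\int_0^\infty\psi\le3$ and $\psi(u)\le1/u$, the supremum is at most
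\[
\frac{T-t_2}{\sqrt{r_0}}+\int_{t_0}^TM(t')\min\Big\{3,\ \log\frac{T-t'}{(t_2-t')_+}\Big\}\,dt' .
\]
By dominated convergence, $\gamma(t_2)\to0$ as $t_2\to T$. Theorem \ref{thm.energy} now yields
\[
L\le C+\log\Big(e+\sup_{[t_1,t_2]}Y\Big)+C\gamma(t_2)L .
\]
Fix $t_2$ with $C\gamma(t_2)\le1/2$ and let $t^*\to T$. It follows that $Y$ is bounded on $[t_1,T)$.

Since $s$ was arbitrary, all $C^k(\overline\Om_t)$ norms of $v$, $B$ and $P$ are bounded on $[0,T)$; for $P$ we use Lemma \ref{lem.P}. By the equations, $X$, $v\circ X$, $B\circ X$ and their first time derivatives are bounded in every $C^k(\overline\Om_0)$. These functions therefore converge in $C^\infty$, and the limit of $X$ is an embedding. The family $P\circ X$ is precompact in $C^\infty$. It converges because the limiting Dirichlet problem has only one solution. The constraints and the bound $a\ge c_0$ pass to the limit.
\end{proof}

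\appendix

\section{Function Spaces and Some Estimates}

Sobolev and Besov spaces on a domain are defined by restriction. Stein's extension operator \cite{St} is bounded on $L^\infty$, $W^{1,\infty}$, $H^\sigma$ for $\sigma\ge0$, and $B^\sigma_{\infty,q}$ for $\sigma>0$. Rychkov's extension operator \cite{Ry} is bounded on $B^\sigma_{p,q}$ for all real $\sigma$ simultaneously. On adapted domains their bounds depend only on the indices and the atlas. We use them, with cutoffs, to transfer \eqref{prod} and Lemma \ref{lem.comp} to $\Om$ and to the half-space.

The norm of $B^{1/2}_{\infty,1}(\Om)$ is equivalent to $\norm f_{L^\infty}+\int_0^1\omega_f(r)r^{-3/2}dr$. For an integer $k\ge0$ and $0\le\sigma<1$, the norm of $H^{k+\sigma}(\Om)$ is equivalent to $[f]_{k+\sigma}$, where
\begin{equation}\label{gag}
[f]^2_{k+\sigma}=\sum_{|\gamma|\le k}\norm{\D^\gamma f}^2_{L^2(\Om)}+\sum_{|\gamma|=k}\iint_{\Om\times\Om}\frac{|\D^\gamma f(x)-\D^\gamma f(y)|^2}{|x-y|^{n+2\sigma}}\,dx\,dy .
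\end{equation}
The second sum is omitted if $\sigma=0$.

We also use the following case of the intrinsic characterization in \cite{Ry}. Let $\Om'=\{x_n<\eta(x')\}$ with $\eta$ Lipschitz. Let $\phi_0\in C_c^\infty$ have nonzero integral and support in a narrow cone about the positive $x_n$-axis. Put $\phi_j(x)=2^{jn}\phi_0(2^jx)-2^{(j-1)n}\phi_0(2^{j-1}x)$ for $j\ge1$. Then the norm of $B^{-1}_{\infty,1}(\Om')$ is equivalent to $\sum_{j\ge0}2^{-j}\norm{\phi_j*f}_{L^\infty(\Om')}$. With a partition of unity, this gives
\begin{equation}\label{rych}
\norm f_{B^{-1}_{\infty,1}(\Om)}\le C\int_0^1\kappa_f(r)\frac{dr}r .
\end{equation}

For $\alpha\le1$, let $\norm f_{(\alpha)}$ be $\norm f_{L^\infty}$ if $\alpha=0$, $\norm{\nb f}_{L^\infty}$ if $\alpha=1$, and $\norm f_{B^\alpha_{\infty,\infty}}$ otherwise. Write Bony's decomposition as $fg=T_fg+T_gf+\mathrm R(f,g)$. The following bounds are standard \cite[Chapter 2]{BCD}. For all real $\sigma$, $\norm{T_gf}_{H^\sigma}\le C\norm g_{L^\infty}\norm f_{H^\sigma}$. For $\sigma>0$, $\alpha,\alpha'\ge0$ and smooth $F$ with $F(0)=0$,
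\begin{equation}\label{prod}
\begin{gathered}
\norm{fg}_{H^\sigma}\le C\norm f_{(-\alpha)}\norm g_{H^{\sigma+\alpha}}+C\norm g_{(-\alpha')}\norm f_{H^{\sigma+\alpha'}},\\
\norm{F(f)}_{H^\sigma}\le C(\norm f_{L^\infty})\norm f_{H^\sigma}.
\end{gathered}
\end{equation}

\begin{lemma}
On $\R^{n-1}$, put $|f|_1=\norm f_{W^{1,\infty}}$ and $|f|_{1/2}=\norm f_{B^{1/2}_{\infty,1}}$. For $\alpha,\alpha'\in\{1/2,1\}$,
\begin{align}
\norm{[\La,f]g-\La T_gf}_{L^2}&\le C|f|_\alpha\norm g_{H^{s-\alpha}},\label{com1}\\
\norm{[\La,f]g-g\La f}_{L^2}&\le C|f|_\alpha\norm g_{H^{s-\alpha}}+C|g|_{\alpha'}\norm f_{H^{s-\alpha'}} .\label{com2}
\end{align}
\end{lemma}

\begin{proof}
We have $[\La,f]g-\La T_gf=[\La,T_f]g-(f-T_f)\La g+\La\mathrm R(f,g)$. Each term on the right has $L^2$ norm at most $C|f|_\alpha\norm g_{H^{s-\alpha}}$. For $\alpha=1$ these are the classical estimates for Lipschitz coefficients \cite[Chapters 5 and 6]{Me}. For $\alpha=1/2$, the first term is an almost orthogonal sum of pieces of size $C2^{j(s-1/2)}\norm f_{C^{1/2}}\norm{\Delta_jg}_{L^2}$. The other two are sums of pieces of size $C2^{j/2}\norm{\Delta_jf}_{L^\infty}\norm g_{H^{s-1/2}}$. This proves \eqref{com1}. For \eqref{com2}, apply the same bounds to $\La T_gf-g\La f=[\La,T_g]f-(g-T_g)\La f$.
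\end{proof}

The next lemma is a form of the balanced composition estimates used in \cite{IPTT1}. The proof is Meyer's telescoping argument.

\begin{lemma}\label{lem.comp}
Let $\sigma>0$ and $\alpha\le1$. Let $\Psi=\mathrm{id}+h$ on $\R^d$, where $h\in H^\infty$ and $\norm{\nb h}_{L^\infty}$ is small in terms of $d,\sigma,\alpha$. Then
\[
\norm{f\circ\Psi^{\pm1}}_{H^\sigma}\le C\norm f_{H^\sigma}+C\norm f_{(\alpha)}\norm h_{H^{\sigma+1-\alpha}} .
\]
\end{lemma}

\begin{proof}
Put $\Psi_j=\mathrm{id}+S_jh$ and $S_{-1}=0$. Then $f\circ\Psi=\sum_{j\ge0}g_j$, where
\[
g_j=(\Delta_jf)\circ\Psi_j+\Delta_jh\cdot\int_0^1(\nb S_{j-1}f)(\Psi_{j-1}+\tau\Delta_jh)\,d\tau .
\]
The maps $\Psi_j$ are uniformly bi-Lipschitz. For $k\ge1$ we have $|\nb^k\Psi_j|\le C2^{j(k-1)}$ and $|\nb^kS_jf|\le C2^{j(k-\alpha)}\norm f_{(\alpha)}$. Hence, for all $k\ge0$,
\[
\norm{\nb^kg_j}_{L^2}\le C_k2^{jk}\big(\norm{\Delta_jf}_{L^2}+2^{j(1-\alpha)}\norm f_{(\alpha)}\norm{\Delta_jh}_{L^2}\big).
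\]
We estimate $\Delta_lg_j$ with $k=0$ if $l\le j$, and with some $k>\sigma$ if $l>j$. Summation gives the claim for $\Psi$. Next write $\Psi^{-1}=\mathrm{id}+\tilde h$, so that $\tilde h=-h\circ\Psi^{-1}\in H^\infty$. The case $\alpha=1$ gives
\[
\norm{\tilde h}_{H^{\sigma'}}\le C\norm h_{H^{\sigma'}}+C\norm{\nb h}_{L^\infty}\norm{\tilde h}_{H^{\sigma'}},\qquad\sigma'=\sigma+1-\alpha .
\]
The last term can be absorbed, and the claim for $\Psi^{-1}$ follows.
\end{proof}

\begin{lemma}\label{lem.chart}
For a smooth adapted domain, $\sum\norm\eta_{H^s}\le C+C\sum\norm{\chi\eta}_{H^s}$, where the sums run over the charts and $C$ depends only on $n$, $s$ and the atlas.
\end{lemma}

\begin{proof}
Fix a chart and a ball of radius $R/8$ centered in $\{|x'|\le6R\}$. The part of $\Ga$ above this ball lies in the cylinder $Q(R)$ of some chart with coordinates $y$. There it is the graph of $h=\chi\eta$ for that chart, and $|\nb h|\le C(n)\eps_0$. The vertical axes of the two charts make an angle $O(\eps_0)$, since both are close to $N$.

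On this graph, $x'=\mathsf A(\Psi(y'))$, where $\mathsf A$ is affine and nearly an isometry, and $\Psi(y')=y'+h(y')\xi$ for a constant vector $\xi$ with $|\xi|\le1$. The height $x_n$ is an affine function of $x'$ and $h(y')=h\circ\Psi^{-1}\circ\mathsf A^{-1}(x')$. By Lemma \ref{lem.comp} with $\alpha=1$, its $H^s$ norm on the ball is at most $C+C\norm h_{H^s}$. Finitely many such balls cover $\{|x'|\le6R\}$.
\end{proof}

\end{document}
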